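\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\pt}{\partial}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\ul}{\underline u}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\aff}{\operatorname{aff}}

\begin{document}

\title[Harmonic maps into the space of K\"ahler potentials]{Dirichlet Problem of Harmonic Map and Wess--Zumino--Witten Equations in the Space of K\"ahler Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study harmonic maps from a compact Riemannian manifold with boundary into the space of K\"ahler potentials, and the Wess--Zumino--Witten equation on a K\"ahler fibration over a Hermitian manifold with boundary. For both equations we prove that the Dirichlet problem has a unique $C^{1,1}$ solution, with no assumption on the shape or the curvature of the base. This regularity is optimal. It extends the theorems of Chen and of Chu, Tosatti and Weinkove from geodesics to bases of every dimension.
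\end{abstract}
\maketitle

\section{Introduction}

The space of K\"ahler potentials is a basic object in the study of canonical metrics. For a compact K\"ahler manifold $(X,\omega)$ of dimension $n$, it is
\[
\cH=\{\phi\in C^\infty(X):\ \omega_\phi=\omega+i\pt\bar\pt\phi>0\}.
\]
With the Mabuchi metric $\int_X\dot\phi^2\omega_\phi^n$ it is formally a symmetric space of nonpositive curvature \cite{D99}. One therefore expects the Dirichlet problem for harmonic maps into $\cH$ to be solvable. The regularity of such maps is the subject of this paper.

We first recall the case of geodesics. Chen \cite{Ch} joined any two points of $\cH$ by a weak geodesic with bounded Laplacian, see also \cite{Bl}. Chu, Tosatti and Weinkove \cite{CTW} proved that it is $C^{1,1}$. Darvas and Lempert \cite{DL} showed that it need not be $C^2$.

A map from a Riemannian manifold $(N,\gamma)$ to $\cH$ is a function $u$ on $N\times X$. It is harmonic if
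\begin{equation}\label{harm}
\Delta_Nu-\gamma^{ab}g^{j\bar k}u_{aj}u_{b\bar k}=0,
\end{equation}
where $g$ is the metric of $\omega_{u(t,\cdot)}$. If $N$ is a complex manifold of dimension $r$ with Hermitian form $\beta$, the natural analogue is the Wess--Zumino--Witten equation
\begin{equation}\label{wzw}
(\omega+i\pt\bar\pt u)^{n+1}\wedge\beta^{r-1}=0 .
\end{equation}
Coifman and Semmes \cite{CS} studied such equations for families of norms by the Perron method. Donaldson \cite{D99} considered \eqref{wzw} over a Riemann surface, where it is the homogeneous complex Monge--Amp\`ere equation. Rubinstein and Zelditch \cite{RZ} solved \eqref{harm} smoothly for toric data, where the Legendre transform makes it linear. Wu \cite{W1,W2} constructed weak solutions of both equations on products by the Perron method, and approximated them by finite-dimensional objects. On a fibration, \eqref{wzw} is the geodesic-Einstein equation of Feng, Liu and Wan \cite{FLW}, see also \cite{Fi}. It generalizes the Hermitian Yang--Mills equation, whose Dirichlet problem was solved in \cite{D92}.

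To our knowledge, $C^{1,1}$ regularity for general $X$ has not been known for \eqref{harm} when $\dim N\ge2$, or for \eqref{wzw} when $r\ge2$. The form $\beta$ vanishes along the fibres, so these are not equations for the eigenvalues of a Hessian with respect to a metric. Thus the results of \cite{CP,CM} do not apply. Moreover, concavity does not control the third derivatives along the base.

Our starting point is Zhu's solution of the quaternionic Dirichlet problem \cite{Zhu}, which builds on \cite{CKNS,Gu,GL} and has recently been extended in \cite{MZ,MWZ}. There a subsolution replaces convexity of the boundary. The errors caused by the lack of symmetries of the operator are absorbed by a sum of squares of tangential derivatives. We use both devices, in the following two settings. In each, $N$ is compact and connected with nonempty smooth boundary, and $\pi:\cX\to N$ has compact complex fibres of dimension $n$.

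\begin{itemize}
\item[(R)] $(N,\gamma)$ is Riemannian and $\cX=N\times X$. We write $S(u)$ for the left side of \eqref{harm}.
\item[(C)] $N$ is a domain in a Hermitian manifold $(N',\beta)$ of dimension $r$. The map $\pi$ is the restriction of a proper holomorphic submersion onto $N'$, whose total space carries a closed real $(1,1)$-form $\omega$ that is positive on the fibres. We write
\[
S(u)=\frac r{n+1}\,\frac{(\omega+i\pt\bar\pt u)^{n+1}\wedge\beta^{r-1}}{(\omega+i\pt\bar\pt u)^{n}\wedge\beta^{r}} .
\]
\end{itemize}
Let $g^0$ and $g$ be the metrics given on the fibres by $\omega$ and $\omega+i\pt\bar\pt u$, and put
\[
\cM(u)=S(u)\det g/\det g^0 .
\]
This is a polynomial in the derivatives of $u$. We call $u$ \emph{admissible} if $g>0$ and $S(u)>0$. Throughout, $\varphi\in C^\infty(\pt\cX)$ is a function with $\omega+i\pt\bar\pt\varphi>0$ on each fibre over $\pt N$. Weak solutions are meant in the viscosity sense of Definition \ref{weak}.

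\begin{thm}\label{main}
In both settings the problem
\begin{equation}\label{dp0}
\cM(u)=0\ \text{ in }\cX,\qquad u=\varphi\ \text{ on }\pt\cX
\end{equation}
has a unique weak solution, and this solution belongs to $C^{1,1}(\cX)$. It satisfies $g\ge0$ and $\cM(u)=0$ almost everywhere.
\end{thm}

We obtain it from an estimate that does not depend on a lower bound for the right side.

\begin{thm}\label{nondeg}
For every positive $f\in C^\infty(\cX)$ there is a unique admissible $u\in C^\infty(\cX)$ with
\begin{equation}\label{dpf}
\cM(u)=f\ \text{ in }\cX,\qquad u=\varphi\ \text{ on }\pt\cX.
\end{equation}
It satisfies $\|u\|_{C^2(\cX)}\le C$, where $C$ depends only on the geometric data, on $\varphi$, and on upper bounds for $\sup f$ and $\|d\log f\|_{C^1}$.
\end{thm}

No condition on $\pt N$ is needed, because a subsolution always exists.

\begin{prop}\label{sub}
The function $\varphi$ extends smoothly to $\cX$ with $\omega+i\pt\bar\pt\varphi>0$ on every fibre. There is $\rho\in C^\infty(N)$, vanishing on $\pt N$, such that $S(w-K\rho)=S(w)+K$ for all constants $K$ and all $w$ with positive fibre metric. In particular $\varphi-K\rho$ is a subsolution of \eqref{dpf} for large $K$.
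\end{prop}

In setting (R) the solution is also harmonic in the variational sense.

\begin{cor}\label{energy}
In setting (R) let $\mathcal E(w)=\int_N\int_X|d_Nw|^2\omega_w^n\,dV_\gamma$. If $u$ solves \eqref{dp0}, then $\mathcal E(u)$ is the infimum of $\mathcal E$ over all smooth maps $N\to\cH$ with boundary value $\varphi$.
\end{cor}

\begin{rmk}
The class $C^{1,1}$ cannot be replaced by $C^2$, in any dimension of the base. Let $N$ be the product of an interval and a flat torus, let $\cX=N\times X$, and take data that are constant along the torus. By uniqueness the solution is a weak geodesic, and the examples of \cite{DL} apply. Note also that adding a multiple of $\rho$ reduces the geodesic-Einstein equation $S(u)=\mathrm{const}$ to $S(u)=0$.
\end{rmk}

Section 2 contains the algebra of the operator. In Section 3 we bound the fibre metric, the gradient, and the second derivatives on the boundary. The full real Hessian, which is the main difficulty, is bounded in Section 4. In Section 5 we construct the subsolution and finish the proofs.

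\section{Linear algebra of the operator}

Fix a finite atlas of coordinates $(t,z)\in\mathbb R^m\times\mathbb C^n$ on $\cX$ with the following properties. We have $\pi=t$, and $N=\{t^m\ge0\}$ in boundary charts. The $z^j$ are holomorphic, on $X$ in (R) and on $\cX$ in (C). Finally $\omega=i\pt\bar\pt\psi$, where $\psi=\psi(z)$ in (R).

The indices $a,b,c,e$ refer to $t$, the index $x$ to the $2n$ real coordinates of the fibre, and $I,J$ to all real coordinates. Subscripts on functions are partial derivatives.

Let $W_1,\dots,W_r$ be a local orthonormal frame of $TN$ in (R), so that $r=m$. In (C) let it be a unitary frame of $T^{1,0}N$. In both cases $\gamma^{ab}=\operatorname{Re}\sum_\alpha W^a_\alpha\bar W^b_\alpha$ defines a Riemannian metric on $N$. Let $\Gamma$ be the Levi-Civita connection in (R), and the flat connection of a holomorphic chart of $N$ in (C). For a real function $\phi$, define a Hermitian form $\Omega[\phi]$ in the basis $W_\alpha,\pt/\pt z^j$ by
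\begin{equation}\label{Om}
\Omega[\phi]_{\alpha\bar\beta}=W_\alpha^a\bar W_\beta^b(\phi_{ab}-\Gamma_{ab}^c\phi_c),\qquad
\Omega[\phi]_{\alpha\bar k}=W_\alpha^a\phi_{a\bar k},\qquad
\Omega[\phi]_{j\bar k}=\phi_{j\bar k}.
\end{equation}
The coefficients in \eqref{Om} depend only on $t$. We put $v=u+\psi$ and $\Omega=\Omega[v]$.

Suppose that the block $g=(\Omega_{j\bar k})$ is positive. There are unique vertical $(1,0)$-vectors $\xi_\alpha$ such that $D_\alpha=W_\alpha+\xi_\alpha$ is $\Omega$-orthogonal to all $\pt/\pt z^j$. In both settings
\begin{equation}\label{Smin}
S=\sum_\alpha\big(\Omega_{\alpha\bar\alpha}-g^{j\bar k}\Omega_{\alpha\bar k}\Omega_{j\bar\alpha}\big)
=\sum_\alpha\Omega(D_\alpha,\bar D_\alpha)
=\min_{\zeta}\sum_\alpha\Omega(W_\alpha+\zeta_\alpha,\overline{W_\alpha+\zeta_\alpha}),
\end{equation}
where the minimum is over vertical $(1,0)$-vectors $\zeta_\alpha$.

Thus $S$ is concave and homogeneous of degree one in $\Omega$. The set $\cC=\{g>0,\ S>0\}$ is an open convex cone whose closure contains the nonnegative forms. The polynomial $S\det g$ is homogeneous of degree $n+1$, and it does not decrease on $\cC$ when an element of $\overline\cC$ is added. It vanishes on $\pt\cC$, since it is nonnegative on $\overline\cC$ and nonpositive when $g\geq0$ is singular.

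\begin{defn}\label{weak}
A function $u\in C^0(\cX)$ is a weak solution of $\cM(u)=0$ if the following holds for smooth $w$ at interior points. At a local maximum of $u-w$ we have $\Omega[w+\psi]\in\overline\cC$. At a local minimum of $u-w$ we have $\Omega[w+\psi]\notin\cC$.
\end{defn}

Let $G=\log S+\log\det g$, a concave function on $\cC$. Let $E_1,\dots,E_n$ be a $g$-unitary vertical frame and put $D_{r+j}=\sqrt S\,E_j$. The index $\alpha$ runs from $1$ to $r$, and $\mu$ from $1$ to $r+n$.

\begin{lem}\label{alg}
For every Hermitian form $\Xi$ we have $SG'(\Xi)=\sum_\mu\Xi(D_\mu,\bar D_\mu)$ and
\begin{equation}\label{conc}
-SG''(\Xi,\Xi)\ge2\sum_{\alpha,j}|\Xi(D_\alpha,\bar E_j)|^2+S\sum_{j,k}|\Xi(E_k,\bar E_j)|^2 .
\end{equation}
\end{lem}

\begin{proof}
Minimizing in \eqref{Smin} gives
\[
S(\Omega+s\Xi)=S+s\sum_\alpha\Xi(D_\alpha,\bar D_\alpha)-s^2\sum_{\alpha,j}|\Xi(D_\alpha,\bar E_j)|^2+O(s^3).
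\]
Combine this with $(\log S)''\le S''/S$ and the usual derivatives of $\log\det g$.
\end{proof}

From here to the end of Section 4, $u$ is a smooth admissible solution of \eqref{dpf}. The constants $C,c>0$ and those implied by $O(\cdot)$ depend only on the quantities in Theorem \ref{nondeg}. In a chart the equation reads
\begin{equation}\label{chart}
G(\Omega[v])=F:=\log f+\log\det\psi_{j\bar k},
\end{equation}
and the first two derivatives of $F$ are bounded. Fix a Riemannian metric on $\cX$ and put
\[
L\phi=\sum_\mu\Omega[\phi](D_\mu,\bar D_\mu),\qquad
\|d\phi\|^2=\sum_\mu|D_\mu\phi|^2,\qquad
\cT=1+\sum_\mu|D_\mu|^2 .
\]
Here $\phi$ is real. For a system of real or complex functions, $\|d\phi\|^2$ is summed over all real components. The operator $L$ is $S$ times the linearization of $\log\cM$. It is globally defined and elliptic, and $L\phi^2=2\phi L\phi+2\|d\phi\|^2$. For a fixed smooth function $\chi$,
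\begin{equation}\label{leib}
L(\chi\phi)-\chi L\phi=
\begin{cases}
O(\cT^{1/2}\|d\phi\|+\cT|\phi|)&\text{in general},\\
O(\|d\phi\|+|\phi|)&\text{if }\chi=\chi(t).
\end{cases}
\end{equation}
The inequality of the means gives $\cT\ge cS\tr_gg^0\ge cS(S/f)^{1/n}$. Hence
\begin{equation}\label{Sb}
S\le C\cT^{n/(n+1)}\le C\cT .
\end{equation}
Also $Lv=(n+1)S$, so $|Lu|\le C\cT$.

Let $Q_{IJ}=-SG''(\pt_I\Omega,\pt_J\Omega)$, a nonnegative symmetric matrix. Put
\[
\cQ=\sum_IQ_{II},\qquad \cQ_X=\sum_xQ_{xx},\qquad P=\sum_I\|dv_I\|^2,\qquad P_X=\sum_x\|dv_x\|^2 .
\]
These quantities depend on the chart. This is harmless, because we only add inequalities at one point in one chart.

\begin{lem}\label{diff}
We have
\begin{align}
Lv_x&=O(\cT),\qquad Lv_a=O\Big(\cT+|d_tv|+\sum_{\alpha,b}|D_\alpha v_b|\Big),\label{d1}\\
Lv_{xx'}&=Q_{xx'}+O(\cT),\qquad
Lv_{xa}=Q_{xa}+O\Big(\cT+\sum_b\big(|v_{xb}|+\|dv_{xb}\|\big)\Big),\label{d2}\\
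Lv_{ab}&=Q_{ab}+O\Big(\cT+|d_tv|+P^{1/2}+\sum_{c,e}\big(|v_{ce}|+\|dv_{ce}\|\big)\Big).\label{d3}
\end{align}
If $g\le Cg^0$, then also
\begin{equation}\label{d4}
\sum_{\mu,k}|D_\mu v_{x\bar k}|^2\le CQ_{xx},\qquad
\sum_{\mu,k}|D_\mu v_{a\bar k}|^2\le C\Big(Q_{aa}+\sum_{b,k}|v_{b\bar k}|^2\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $\ell_I$ and $\ell_{IJ}$ be obtained from $L$ by differentiating the coefficients in \eqref{Om}, with the components of the $D_\mu$ in the basis $W_\alpha,\pt/\pt z^j$ held fixed. They vanish if one of the indices is vertical. Otherwise
\begin{align*}
\ell_a\phi&=2\operatorname{Re}\sum_\alpha(\pt_a\bar W_\alpha^c)D_\alpha\phi_c+O(|d_t\phi|),\\
\ell_{ab}\phi&=2\operatorname{Re}\sum_\alpha(\pt_a\pt_b\bar W_\alpha^c)D_\alpha\phi_c+O(|d_t^2\phi|+|d_t\phi|).
\end{align*}
Differentiating \eqref{chart} gives
\[
Lv_I=SF_I-\ell_Iv,\qquad Lv_{IJ}=Q_{IJ}+SF_{IJ}-\ell_Iv_J-\ell_Jv_I-\ell_{IJ}v .
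\]
With \eqref{Sb} this proves \eqref{d1}--\eqref{d3}.

Next, $(\pt_I\Omega)(D_\mu,\pt/\pt\bar z^k)$ equals $D_\mu v_{I\bar k}$, apart from the term $(\pt_IW_\mu^b)v_{b\bar k}$ when $\mu\le r$. If $g\le Cg^0$, then $\pt/\pt z^k$ has bounded $g$-length, and \eqref{conc} gives \eqref{d4}.
\end{proof}

\section{$C^1$ estimates and partial $C^2$ estimates}

Let $\varphi$ and $\rho$ be as in Proposition \ref{sub}, and put $\ul=\varphi-K\rho$.

\begin{lem}\label{barrier}
For a suitable constant $K$,
\begin{equation}\label{bar}
L(\ul-u)\ge c_0\cT,\qquad \ul\le u\le\varphi+K\rho .
\end{equation}
In particular $|u|\le C$ on $\cX$, and $|du|\le C$ on $\pt\cX$.
\end{lem}

\begin{proof}
The form $\Omega[\varphi+\psi]$ is positive on vertical vectors, and the vectors $\pi_*D_\mu$ are bounded. Hence, for some $c_0>0$ independent of $K$,
\[
L(\ul-u)=\sum_\mu\Omega[\varphi+\psi](D_\mu,\bar D_\mu)+K-(n+1)S\ge2c_0\cT-C+K-(n+1)S.
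\]
By \eqref{Sb} we have $(n+1)S\le c_0\cT+C$. This gives the first inequality for large $K$, and then $\ul\le u$ by the maximum principle.

We also take $K>\sup S(\varphi)$. At an interior maximum of $u-\varphi-K\rho$ we would have $S(\varphi)-K\ge S(u)>0$, which is impossible.
\end{proof}

\noindent{\bf Step 1. The metric on the fibres.}

The next bound is the Aubin--Yau estimate \cite{Y}, taken along the fibres as He \cite{He} did for geodesics.

\begin{lem}\label{fibre}
We have $g\le Cg^0$, and the derivative $d_Xu$ along the fibres is bounded.
\end{lem}

\begin{proof}
Maximize $\log\big(g(Z,\bar Z)/g^0(Z,\bar Z)\big)+A(\ul-u)$ over all nonzero vertical $(1,0)$-vectors $Z$. On $\pt\cX$ this function is bounded. Suppose that the maximum is interior. After a unitary change of $z$ it is attained at $Z=\pt/\pt z^1$, and we may assume $v_{1\bar1}\ge1$ there.

Apply \eqref{d2} and \eqref{conc} to the real and imaginary directions of $z^1$. With $\Xi=\pt\Omega/\pt z^1$ we get
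\[
Lv_{1\bar1}\ge\sum_{\mu,j}|\Xi(D_\mu,\bar E_j)|^2-C\cT\ge\frac{\|dv_{1\bar1}\|^2}{v_{1\bar1}}-C\cT .
\]
For the vertical $D_\mu$ we used that $\pt\Omega/\pt\bar z^1$ is the adjoint of $\Xi$. For the last step, choose $E_1=v_{1\bar1}^{-1/2}\pt/\pt z^1$. Therefore
\[
L\big(\log v_{1\bar1}-\log\psi_{1\bar1}+A(\ul-u)\big)\ge(Ac_0-C)\cT,
\]
a contradiction for large $A$. So $g\le Cg^0$.

Now $u$ and its Laplacian are bounded on each fibre. The $W^{2,p}$ estimate on the fibre bounds $d_Xu$.
\end{proof}

\noindent{\bf Step 2. The gradient.}

\begin{lem}\label{grad}
We have $|du|\le C$.
\end{lem}

\begin{proof}
Call the orthogonal complement of the fibres \emph{horizontal}. Let $p$ be the horizontal part of $du$, regarded as a covector on $N$. In a $\gamma$-orthonormal frame its components have the form $\chi^a(t)v_a+\aff(v_x)$. Here and below, $\aff$ denotes an affine function of the indicated variables with fixed smooth coefficients.

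By \eqref{leib}, \eqref{d1} and Lemma \ref{fibre},
\[
|Lp|\le C\big(\|dp\|+|p|+\cT+P_X\big),\qquad L|d_Xu|^2\ge cP_X-C\cT .
\]
Put $\Lambda_1=1+\sup|p|$. The first inequality gives $L|p|^2/\Lambda_1\ge-C(|p|+\cT+P_X)$. Since $D_\alpha u=W_\alpha u+O(|\xi_\alpha|)$, we also have $Lu^2\ge c|p|^2-C\cT$. Hence, for $1\ll A_1\ll A_2$,
\[
L\Big(\frac{|p|^2}{\Lambda_1}+u^2+A_1|d_Xu|^2+A_2(\ul-u)\Big)>0 .
\]
This function attains its maximum on $\pt\cX$. So $\sup|p|^2\le C\Lambda_1$, and $p$ is bounded.
\end{proof}

\noindent{\bf Step 3. Second derivatives on the boundary.}

\begin{lem}\label{bdry}
All second derivatives of $u$ are bounded on $\pt\cX$.
\end{lem}

\begin{proof}
Work in a boundary chart, near a point $x_0\in\pt\cX$.

\smallskip
\noindent{\bf Part I. Tangential derivatives.} For $I,J\ne m$ we have $u_{IJ}=\varphi_{IJ}$ on $\{t^m=0\}$.

\smallskip
\noindent{\bf Part II. Mixed derivatives.} For $I\ne m$ put $y_I=(u-\varphi)_I$. These functions are bounded and vanish on $\{t^m=0\}$. Let $Y=\sum_{I\ne m}\|dy_I\|^2$. We claim that
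\begin{equation}\label{normal}
\sum_{\alpha,b}|D_\alpha v_b|\le C(\cT+Y^{1/2}).
\end{equation}
For $b\ne m$ this is clear. To treat $b=m$, consider
\[
\Sigma_{\alpha\bar\beta}:=\Omega(D_\alpha,\bar D_\beta)=\Omega(D_\alpha,\bar W_\beta)=\bar W_\beta^bD_\alpha v_b+O(1).
\]
This matrix is Hermitian, with trace $S\le C\cT$. After a unitary change of the $W_\alpha$ at the point considered, $W_\beta^m=0$ for $\beta\ge2$ and $|W_1^m|\ge c$. The columns of $\Sigma$ with $\beta\ge2$ are then bounded by the right side of \eqref{normal}. The same holds for the first column, by symmetry and the bound on the trace. Since $|W_1^m|\ge c$, this proves \eqref{normal}.

By \eqref{d1} and \eqref{normal} we have $|Ly_I|\le C(\cT+Y^{1/2})$. As in \cite{Zhu}, the squares absorb this error:
\[
L\Big(\pm y_I+\sum_{J\ne m}y_J^2\Big)\ge2Y-C(\cT+Y^{1/2})\ge-C\cT .
\]
On a coordinate half-ball of fixed radius about $x_0$, consider
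\[
w=\pm y_I+\sum_{J\ne m}y_J^2-A_1|(t,z)-x_0|^2+A_2(\ul-u).
\]
For large $A_1$ we have $w\le0$ on the boundary of the half-ball. For $A_2\gg A_1$ we have $Lw\ge0$, by \eqref{bar}. Thus $w\le0=w(x_0)$, and so $w_m(x_0)\le0$. This gives $|u_{Im}(x_0)|\le C$.

\smallskip
\noindent{\bf Part III. The double normal derivative.} On $\pt\cX$ the metric $g$ is the fixed positive metric determined by $\varphi$. So $S=f\det g^0/\det g$ is bounded there. By Parts I and II and \eqref{Smin}, the trace $\sum_\alpha\Omega_{\alpha\bar\alpha}$ is bounded. The coefficient of $v_{mm}$ in this trace is $\gamma^{mm}\ge c$. Hence $|u_{mm}|\le C$.
\end{proof}

\section{The full real Hessian}

Let $\nabla^2u$ be the Hessian for the fixed metric on $\cX$. We split it into two tensors.

The first is $B(Z,V)=\nabla^2u(Z,V)$, where $Z$ is a vertical $(1,0)$-vector and $V$ is arbitrary. The second, $h$, is the restriction of $\nabla^2u$ to horizontal vectors. We regard $h$ as a form on $\pi^*TN$, and take its norm and trace with respect to $\gamma$. Put
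\[
\Lambda_B=1+\sup|B|,\qquad\Lambda=\Lambda_B+\sup|h| .
\]
We must bound $\Lambda$. We first show that $\Lambda\le C\Lambda_B$. Then we bound $\Lambda_B$, using that $B$ is almost holomorphic in the directions $D_\mu$. The second step is related to the treatment of the largest eigenvalue in \cite{CTW}.

Below, $L$ and $D_\mu$ act on the components of $B$ and $h$ in local orthonormal frames. For $h$ the frame is pulled back from $N$. The components have the form
\begin{equation}\label{comp}
B=\chi^{jI}(t,z)\,v_{jI}+\aff(v_I),\qquad h=\chi^{ab}(t)\,v_{ab}+\aff(v_{xI},v_I),
\end{equation}
where the linear maps $\chi$ are invertible. In particular $\tr h=\gamma^{ab}v_{ab}+\aff(v_{xI},v_I)$.

\begin{lem}\label{ineq}
Let $\mathcal R=\|dh\|+\Lambda+\cT^{1/2}\|dB\|+\Lambda_B\cT+P$. Then
\begin{align}
|LB|&\le C\big(\sqrt{\cQ_X\cQ}+\cT^{1/2}\|dB\|+(1+|B|)\cT+P\big),\label{LB}\\
\sum_\mu|\bar D_\mu B|^2&\le C\big(\cQ+(1+|B|)^2\cT+P\big),\label{DB}\\
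|Lh|&\le C(\cQ+\mathcal R),\qquad L\tr h\ge c\cQ-C(\cQ_X+\mathcal R),\label{Lh}\\
|h|^2&\le C(P+\Lambda_B^2\cT),\qquad \tr h\ge-C\Lambda_B .\label{hP}
\end{align}
Moreover, there is a function $\Psi_1$ on $\cX$ with $|\Psi_1|\le C$ and
\begin{equation}\label{Psi1}
L\Psi_1\ge\cQ_X+P+\cT .
\end{equation}
\end{lem}

\begin{proof}
Since $u$ is real, \eqref{comp} gives
\begin{gather*}
|v_{xI}|\le C(1+|B|),\qquad
\|dv_{xI}\|\le C\big(\|dB\|+(1+|B|)\cT^{1/2}+P^{1/2}\big),\\
|v_{ab}|\le C\Lambda,\qquad \|dv_{ab}\|\le C\mathcal R .
\end{gather*}
By \eqref{d1} we have $|Lv_I|\le C(\cT+P^{1/2})$, so $|L\aff(v_I)|\le C(\cT+P)$. Also $|Q_{xI}|\le\sqrt{\cQ_X\cQ}$. Now \eqref{d2} and \eqref{leib} give \eqref{LB}, and the same bound for $L\aff(v_{xI},v_I)$. Inequality \eqref{DB} follows from \eqref{d4}, because $\bar D_\mu v_{jI}=\overline{D_\mu v_{I\bar j}}$.

For \eqref{Lh} we use \eqref{d3} and the second case of \eqref{leib}. For the trace we also use $\gamma^{ab}Q_{ab}\ge c(\cQ-\cQ_X)$, and absorb $C\sqrt{\cQ_X\cQ}$ by Young's inequality.

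The first part of \eqref{hP} follows from $W_\alpha^av_{ab}=D_\alpha v_b-\xi_\alpha^jv_{jb}$, since $\sum_\alpha|W^a_\alpha v_{ab}|^2=\gamma^{ac}v_{ab}v_{cb}$. The second follows from $\sum_\alpha\Omega_{\alpha\bar\alpha}\ge S>0$.

Finally, \eqref{d1}, \eqref{d2} and \eqref{d4} give
\[
L\tr_{g^0}g\ge c\cQ_X-C\cT,\qquad L|du|^2\ge cP-C\cT .
\]
So we may take $\Psi_1=A_1(\tr_{g^0}g+|du|^2)+A_2(\ul-u)$ with $1\ll A_1\ll A_2$.
\end{proof}

\begin{lem}\label{horiz}
We have $\Lambda\le C\Lambda_B$. Moreover, there is a function $\Psi$ on $\cX$ with $0\le\Psi\le C$ and
\begin{equation}\label{Psi}
L\Psi\ge c_1\frac{\cQ}{\Lambda_B}+\cQ_X+P+\cT .
\end{equation}
\end{lem}

\begin{proof}
For a small constant $\theta>0$ put
\[
\Phi=\tr h+\theta\Big(\frac{|h|^2}{\Lambda}+\frac{|B|^2}{\Lambda_B}\Big).
\]
By \eqref{LB} and \eqref{Lh},
\[
L\Phi\ge(c-C\theta)\cQ+2\theta\Big(\frac{\|dh\|^2}{\Lambda}+\frac{\|dB\|^2}{\Lambda_B}\Big)-C(\cQ_X+\mathcal R).
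\]
Fix $\theta$ so that $c_1=c-C\theta>0$. Young's inequality absorbs the terms $\|dh\|$ and $\cT^{1/2}\|dB\|$ of $\mathcal R$, and leaves
\begin{equation}\label{LPhi}
L\Phi\ge c_1\cQ-C(\cQ_X+P+\Lambda_B\cT+\Lambda).
\end{equation}
Hence, for a large constant $A$, the function $\Phi_1=\Phi+A\Lambda_B\Psi_1$ satisfies
\[
L\Phi_1\ge\Lambda_B(P+\cT)-C\Lambda .
\]

Let $x_0$ be a maximum point of $\Phi_1$. Evaluating $\Phi_1$ where $|h|$ is largest, and using \eqref{hP}, we find $\Phi_1(x_0)\ge\theta\Lambda-C\Lambda_B$. On the other hand $\Phi_1(x_0)\le C|h(x_0)|+C\Lambda_B$. Therefore
\[
\Lambda\le C\big(|h(x_0)|+\Lambda_B\big).
\]
If $x_0\in\pt\cX$, then $|h(x_0)|\le C$ by Lemma \ref{bdry}. Otherwise $\Lambda_B(P+\cT)\le C\Lambda$ at $x_0$, and \eqref{hP} gives $|h(x_0)|^2\le C\Lambda_B\Lambda$. In both cases $\Lambda\le C\Lambda_B$.

It follows that $\Phi/\Lambda_B$ is bounded. By \eqref{LPhi} and \eqref{Psi1}, the function $\Psi=\Phi/\Lambda_B+A'\Psi_1+A''$ has the required properties for large constants $A'$ and $A''$.
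\end{proof}

\begin{lem}\label{log}
Let $\mathcal S=\cQ_X+P+\cT+\cQ/|B|^2$. Wherever $|B|\ge1$,
\[
L\log|B|^2\ge-C_1\big(\mathcal S+\mathcal S^{1/2}\|d\log|B|^2\|\big).
\]
\end{lem}

\begin{proof}
Split $D_\mu B$ into its component in the complex line of $B$, of length $r_\mu$, and the orthogonal component, of length $o_\mu$. Put
\[
y_\mu=|\bar D_\mu B|,\qquad s_\mu=\big|D_\mu|B|^2\big|\big/|B| .
\]
Since $D_\mu|B|^2=\langle D_\mu B,B\rangle+\langle B,\bar D_\mu B\rangle$, we have $|s_\mu-r_\mu|\le y_\mu$. This implies
\[
r_\mu^2+y_\mu^2-s_\mu^2\ge-2s_\mu y_\mu .
\]
Let $o,y,s$ be the Euclidean norms of $(o_\mu),(y_\mu),(s_\mu)$. Then $s/|B|=\|d\log|B|^2\|$ and $\|dB\|\le C(o+y+s)$. From
\[
L|B|^2=2\operatorname{Re}\langle LB,B\rangle+\sum_\mu\big(|D_\mu B|^2+|\bar D_\mu B|^2\big)
\]
we obtain
\[
L\log|B|^2\ge\frac{o^2-2sy}{|B|^2}-\frac{2|LB|}{|B|}.
\]
By \eqref{DB} we have $y/|B|\le C\mathcal S^{1/2}$. Also $\sqrt{\cQ_X\cQ}/|B|\le\mathcal S$. So \eqref{LB} gives
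\[
\frac{2|LB|}{|B|}\le C\mathcal S+C\cT^{1/2}\frac{o+y+s}{|B|}\le\frac{o^2}{|B|^2}+C\mathcal S+C\mathcal S^{1/2}\frac s{|B|}.
\]
Substituting these two bounds proves the lemma.
\end{proof}

\begin{prop}\label{C2}
We have $\|u\|_{C^2(\cX)}\le C$.
\end{prop}

\begin{proof}
By Lemma \ref{horiz} it suffices to bound $\Lambda_B$. Fix $\kappa>2C_1+C_1^2$, and let $x_1$ be a maximum point of $\log|B|^2+e^{\kappa\Psi}$. Since $\Psi$ is bounded, $|B(x_1)|\ge c\sup|B|$.

Suppose that $\Lambda_B$ is large. Then $x_1$ is an interior point, by Lemma \ref{bdry}. Also $|B(x_1)|\ge1$ and $|B(x_1)|^2\ge\Lambda_B/c_1$. So \eqref{Psi} gives $L\Psi\ge\mathcal S$ at $x_1$.

Put $\sigma=\kappa e^{\kappa\Psi(x_1)}\ge\kappa$. At $x_1$ we have $d\log|B|^2=-\sigma\,d\Psi$, and Lemma \ref{log} yields
\[
0\ge-C_1\mathcal S-C_1\sigma\mathcal S^{1/2}\|d\Psi\|+\sigma\big(\mathcal S+\kappa\|d\Psi\|^2\big)\ge\Big(\frac\sigma2-C_1\Big)\mathcal S>0 .
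\]
This contradiction bounds $\Lambda_B$.
\end{proof}

\section{Construction of a subsolution and end of the proofs}

\begin{proof}[Proof of Proposition \ref{sub}]
Any smooth extension of $\varphi$ has positive fibre metric over a neighbourhood of $\pt N$. Multiply it by a cutoff function $0\le\chi(t)\le1$ that is supported in this neighbourhood and equals $1$ on $\pt N$. The new fibre metric is a convex combination of positive metrics, so it is positive everywhere.

Let $\rho$ solve the linear elliptic problem
\[
\sum_\alpha\Omega[\rho]_{\alpha\bar\alpha}=-1\ \text{ in }N,\qquad \rho=0\ \text{ on }\pt N.
\]
Since $\rho$ is constant on the fibres, \eqref{Smin} gives $S(w-K\rho)=S(w)+K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg}]
The estimate is Proposition \ref{C2}, and uniqueness follows from the maximum principle.

For existence, let $u_0=\varphi-K\rho$ be admissible. Consider \eqref{dpf} with right side $(1-s)\cM(u_0)+sf$, for $0\le s\le1$. It is solvable at $s=0$. The set of solvable $s$ is open, because $L$ is elliptic and has no term of order zero.

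Proposition \ref{C2} holds uniformly in $s$. The right sides are bounded below, so $\Omega$ stays in a compact subset of $\cC$. There \eqref{chart} is concave and uniformly elliptic. The Evans--Krylov theorem up to the boundary \cite{Kr,CKNS} and Schauder theory bound all derivatives of $u$. Hence the set of solvable $s$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $0<\varepsilon<1/2$ let $u_\varepsilon$ solve \eqref{dpf} with $f=\varepsilon$. These functions are bounded in $C^2(\cX)$ independently of $\varepsilon$. So a subsequence converges in $C^1$ to some $u\in C^{1,1}(\cX)$.

We check Definition \ref{weak}. We may assume that the extremum of $u-w$ is strict, so that $u_\varepsilon-w$ has one of the same kind at nearby points. At a maximum, $\Omega[w+\psi]\ge\Omega[u_\varepsilon+\psi]$, so the limit lies in $\overline\cC$. At a minimum, if $\Omega[w+\psi]$ lay in $\cC$, we would get $\varepsilon=\cM(u_\varepsilon)\ge\cM(w)\ge c>0$. This is false for small $\varepsilon$. Thus $u$ is a weak solution.

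At every point where $u$ is twice differentiable, the definition gives $\Omega[u+\psi]\in\pt\cC$. Hence $g\ge0$ and $\cM(u)=0$ almost everywhere.

For uniqueness let $u'$ be any weak solution with boundary value $\varphi$. Take an admissible $\ul=\varphi-K\rho$ with $\cM(\ul)\ge1$, and put $\delta=(2\varepsilon)^{1/(n+1)}$. We claim that
\begin{equation}\label{sand}
(1-\delta)u'+\delta\ul\le u_\varepsilon\le u'.
\end{equation}
The function $u'-u_\varepsilon$ has no interior minimum, because $u_\varepsilon$ is admissible. This gives the second inequality.

If the first one fails, then $u'-w$ has an interior maximum, where $w=(u_\varepsilon-\delta\ul)/(1-\delta)$. At that point $\Omega[u_\varepsilon+\psi]\in\overline\cC+\delta\,\Omega[\ul+\psi]$. So $\varepsilon=\cM(u_\varepsilon)\ge\delta^{n+1}=2\varepsilon$, which is absurd.

Letting $\varepsilon\to0$ in \eqref{sand} gives $u'=u$. It also shows that the whole family $u_\varepsilon$ converges to $u$.
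\end{proof}

\begin{proof}[Proof of Corollary \ref{energy}]
We have $d_Nu_\varepsilon\to d_Nu$ uniformly, and $\omega_{u_\varepsilon}^n\to\omega_u^n$ weakly on each fibre \cite{BT}. Thus $\mathcal E(u_\varepsilon)\to\mathcal E(u)$. Each $u_\varepsilon$ is a competitor. So it suffices to prove $\mathcal E(w)\ge\mathcal E(u_\varepsilon)-C_w\varepsilon$ for every competitor $w$.

For $t\in N$ and $\delta>0$, let $\phi(s,t)\in\cH$, $0\le s\le1$, join $u_\varepsilon(t)$ to $w(t)$ and satisfy
\[
\nabla_s\dot\phi=\sigma:=\delta\,\omega^n/\omega_\phi^n .
\]
Here $\nabla_s\eta=\dot\eta-\operatorname{Re}(g^{j\bar k}\dot\phi_j\eta_{\bar k})$ is the Levi-Civita connection of $\cH$. Such a path exists by Theorem \ref{nondeg} for the base $[0,1]$. It is smooth in $t$ by the implicit function theorem.

Let $\eta$ be a first derivative of $\phi$ in $t$. We use the computation of Calabi and Chen \cite{CC}. Since $\cH$ has nonpositive curvature,
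\[
\frac12\frac{d^2}{ds^2}\int_X\eta^2\omega_\phi^n\ge\int_X\eta\,\nabla_t\sigma\;\omega_\phi^n=\int_X\sigma\,g^{j\bar k}\eta_j\eta_{\bar k}\,\omega_\phi^n\ge0 .
\]
So $\mathcal E(\phi(s))$ is convex in $s$. The tension field of $u_\varepsilon$ is $S(u_\varepsilon)=\varepsilon\omega^n/\omega_{u_\varepsilon}^n$. With $\nu$ the outer normal, the first variation formula therefore gives
\[
\mathcal E(w)-\mathcal E(u_\varepsilon)\ge2\int_{\pt N}\int_X\dot\phi(0)\,\pt_\nu u_\varepsilon\,\omega_{\varphi}^n-2\varepsilon\int_N\int_X\dot\phi(0)\,\omega^n .
\]
Since $\ddot\phi>0$, we have $\dot\phi(0)\le w-u_\varepsilon\le C_w$. For $t\in\pt N$ the comparison principle gives $\varphi-C\delta s(1-s)\le\phi\le\varphi$, so $\dot\phi(0)=O(\delta)$ there. Letting $\delta\to0$ finishes the proof.
\end{proof}

\end{document}
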